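\documentclass[a4paper,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\tw}[2]{#1\|_{#2}}
\allowdisplaybreaks

\begin{document}
\title{The Growth of Every Grigorchuk Group up to a Polylogarithmic Factor, and Gaussian Fluctuations for Random Ones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Grigorchuk groups $G_\omega$ are indexed by infinite sequences $\omega$ over three letters. For every $\omega$ that is not eventually constant, we determine the logarithm of the volume $\gamma_\omega(R)$ of the ball of radius $R$ up to a factor $O(\log^6R)$. The constants do not depend on $\omega$. The estimates of Erschler and Zheng lose a factor $R^{\epsilon}$ and apply to a set of sequences of measure zero.

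As a consequence we find the growth of a random Grigorchuk group. Its growth exponent $\alpha$ is given by a Lyapunov exponent, and $\log\log\gamma_\omega(R)-\alpha\log R$ satisfies a central limit theorem and a law of the iterated logarithm, with positive variance. Two independent random Grigorchuk groups almost surely have incomparable growth.
\end{abstract}

\section{Introduction}
\subsection{Growth of Groups}
\IEEEPARstart{G}{rigorchuk} groups \cite{Gri84} were the first groups shown to grow faster than every polynomial and slower than every exponential. Much work has gone into bounding their growth, both from above \cite{Bar98,MP01,BE14,BGV14} and from below \cite{Ers04,EZ20}.

The growth function $\gamma(R)$ of a finitely generated group counts the elements of word length at most $R$. We take $R$ to be an integer throughout. For every positive integer $K$,
\begin{equation}\label{eq:submult}
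\log\gamma(KR)\le K\log\gamma(R).
\end{equation}
One writes $\gamma\lesssim\gamma'$ if $\gamma(R)\le\gamma'(KR)$ for some $K$ and all $R$, and $\gamma\simeq\gamma'$ if this holds in both directions. The $\simeq$-class of $\gamma$ is a quasi-isometry invariant of the group.

\subsection{Grigorchuk Groups}
The vertices of the rooted binary tree are the finite strings over $\{0,1\}$. Automorphisms act on the right, and $g^h=h^{-1}gh$. The \emph{section} $g|_v$ of $g$ at a vertex $v$ is defined by $(vw)g=(vg)(w\,g|_v)$. If $g$ fixes the first level, we write $g=(g|_0,g|_1)$. We say that $g$ is \emph{supported below} $v$ if it fixes every vertex that does not have $v$ as a proper prefix.

Let $V=\{1,b,c,d\}$ be the Klein four-group, and let $\omega=\omega_0\omega_1\cdots$ be a sequence over $\{b,c,d\}$. Let $a$ be the automorphism that flips the first digit. Denote by $e_k:V\to\langle a\rangle$ the homomorphism with kernel $\{1,\omega_k\}$. An element $z\in V$ is \emph{idle at level $k$} if $e_k(z)=1$, and \emph{active at level $k$} otherwise. The group $G_k$ is generated by $a$ and by $V$, where $z\in V$ acts according to
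\begin{equation}\label{eq:rec}
z=(e_k(z),z),
\end{equation}
the entries on the right being read in $G_{k+1}$. The Grigorchuk group $G_\omega$ is $G_0$, and $\gamma_\omega$ is its growth function for the generators $a,b,c,d$.

If $\omega$ is eventually constant, then $G_\omega$ is virtually abelian \cite{Gri84}. We exclude this case from now on. The letters $b,c,d$ are then nontrivial in every $G_k$.

\subsection{Problem Formulation and Relevant Work}
The problem, which goes back to \cite{Gri84}, is to find the asymptotics of $\gamma_\omega$ in terms of $\omega$. The relevant length scales were identified by Bartholdi and Erschler \cite{BE14}.

\begin{definition}[Scales and Gaps]\label{def:scales}
For $z\in\{b,c,d\}$, put $\beta_0(z)=1$ and
\begin{equation*}
L_k=\beta_k(b)+\beta_k(c)+\beta_k(d),\qquad
\beta_{k+1}(z)=\begin{cases}L_k,&z=\omega_k,\\2\beta_k(z),&z\ne\omega_k.\end{cases}
\end{equation*}
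We call $L_n$ the $n$th \emph{scale} of $\omega$. The $n$th \emph{gap} $T_n$ is one plus the greatest length of a block of consecutive letters of $\omega_0\cdots\omega_{n-1}$ in which one of $b,c,d$ does not occur.
\end{definition}

Let $M_z$ be the matrix, indexed by $\{b,c,d\}$, obtained from $2I$ by replacing column $z$ with the all-one vector $\mathbf 1$. Then $L_n=\mathbf 1^{\rm T}M_{\omega_0}\cdots M_{\omega_{n-1}}\mathbf 1$. We will see that $2L_n\le L_{n+1}\le3L_n$.

The weighted norms of \cite{Bar98,MP01,BE14} bound $\log\gamma_\omega(L_n)$ from above by roughly $2^n$. Lower bounds have proved harder. Grigorchuk showed that $\gamma_\omega(R)\gtrsim\exp(\sqrt R)$. When one letter occurs only finitely often, Erschler \cite{Ers04} proved that $\gamma_\omega(R)\gtrsim\exp(R/\log^{O(1)}R)$. For torsion groups, the main result is due to Erschler and Zheng.

\begin{theorem}[{\cite[Theorem B]{EZ20}}]\label{thm:EZ}
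Let $\omega$ have period $q$ and contain all three letters, and let $\rho$ be the spectral radius of $M_{\omega_0}\cdots M_{\omega_{q-1}}$. Then
\begin{equation*}
\lim_{R\to\infty}\frac{\log\log\gamma_\omega(R)}{\log R}=\frac{q\log2}{\log\rho}.
\end{equation*}
\end{theorem}

Their proof constructs random walks with nontrivial Poisson boundary. It applies more generally under their assumption $\mathrm{Fr}(D)$, which requires certain short patterns to recur with bounded gaps, and it gives $\log\gamma_\omega(R)$ up to a factor $R^\epsilon$. A sequence of independent uniform letters almost surely violates this assumption. For such a sequence, Benli, Grigorchuk and Vorobets \cite{BGV14} proved that $\gamma_\omega(R)\lesssim\exp(R^{0.999})$, which left the growth of a typical Grigorchuk group undetermined. We remove the assumption on $\omega$ and replace $R^\epsilon$ by a power of $\log R$. This error is small enough to reveal the second-order term for random $\omega$.

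Section~\ref{sec:results} contains the statements and Section~\ref{sec:proofs} their proofs. Section~\ref{sec:compare} compares two independent random groups. The Appendix supplies a fact about random matrix products. Logarithms are natural unless a base is shown. Outside the Appendix, $C$ denotes a positive absolute constant whose value may change from line to line.

\section{Main Results}\label{sec:results}
\begin{theorem}\label{thm:main}
Let $\omega$ be any sequence that is not eventually constant. If $L_n\le R<L_{n+1}$, then
\begin{equation*}
\frac{2^n}{C\,T_n^6}\;\le\;\log\gamma_\omega(R)\;\le\;C\,T_n\,2^n .
\end{equation*}
\end{theorem}

\emph{Discussion:} We always have $T_n\le n+1\le\log_2R$. Hence, writing $n(R)$ for the index with $L_n\le R<L_{n+1}$,
\begin{equation}\label{eq:loglog}
\log\log\gamma_\omega(R)=n(R)\log2+O(\log\log R),
\end{equation}
uniformly in $\omega$. No restriction is placed on the runs of $\omega$ or on the frequencies of its letters. The error shrinks when the gaps are short. For the random sequences below, $T_n=O(\log n)$ almost surely, so $\log\gamma_\omega(R)$ is determined up to a power of $\log\log R$. When $T_n$ is bounded, the two sides agree up to a constant. The new part of the theorem is the lower bound; the upper bound is a version of the estimate of \cite{BE14}. We have not optimized the exponent $6$, and we do not determine the true polylogarithmic correction when $T_n$ is unbounded.

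\begin{theorem}\label{thm:random}
Let the letters of $\omega$ be independent and identically distributed, each of $b,c,d$ having positive probability. Then $n^{-1}\log L_n$ converges almost surely to a constant $\lambda>\log2$. Put $\alpha=(\log2)/\lambda$ and
\begin{equation*}
X(R)=\log\log\gamma_\omega(R)-\alpha\log R.
\end{equation*}
There is a constant $\nu>0$ with the following properties.
\begin{enumerate}
\item As $R\to\infty$, $X(R)/\sqrt{\log R}$ converges in distribution to a centered Gaussian variable of variance $\nu^2$.
\item Almost surely,
\begin{equation*}
\limsup_{R\to\infty}\frac{X(R)}{\sqrt{2\log R\,\log\log\log R}}=\nu,\qquad
\liminf_{R\to\infty}\frac{X(R)}{\sqrt{2\log R\,\log\log\log R}}=-\nu .
\end{equation*}
\end{enumerate}
For uniformly distributed letters, $0.818<\alpha<0.837$.
\end{theorem}

\emph{Discussion:} Almost every Grigorchuk group therefore has the growth exponent $\alpha$. Nevertheless, by the second part, its growth function is almost surely neither $\lesssim\exp(R^\alpha)$ nor $\gtrsim\exp(R^\alpha)$. Knowing the exponent alone would not give these statements. They need an error of size $o(\sqrt{\log R})$ in \eqref{eq:loglog}.

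\section{Proof of the Main Results}\label{sec:proofs}
\subsection{Preliminaries}
Put $q_k(z)=L_k/2-\beta_k(z)$ for $z\in\{b,c,d\}$. Then $q_0=\frac12\mathbf 1$, the entries of $q_k$ add up to $L_k/2$, and Definition~\ref{def:scales} gives
\begin{equation}\label{eq:q}
L_{k+1}=2L_k+2q_k(\omega_k),\qquad
q_{k+1}(z)=\begin{cases}q_k(\omega_k),&z=\omega_k,\\2q_k(z)+q_k(\omega_k),&z\neq\omega_k.\end{cases}
\end{equation}
In matrix form, $q_{k+1}=M_{\omega_k}q_k$. In particular $q_k$ is positive, and so $2L_k\le L_{k+1}\le3L_k$.

\begin{lemma}\label{lem:gain}
We have $\sum_{k=0}^{n-1}(n-k)^5\,2^{n-k}L_k\le C\,T_n^6L_n$.
\end{lemma}
\begin{IEEEproof}
Suppose that $\omega_k\cdots\omega_{l-1}$ contains all three letters. Choose $z$ with $q_k(z)\ge L_k/6$, and let $j\ge k$ be the first index with $\omega_j=z$. By \eqref{eq:q}, $q_j(z)\ge2^{j-k}L_k/6$, so $L_{j+1}\ge\frac76\,2^{j+1-k}L_k$. Therefore $L_l\ge\frac76\,2^{l-k}L_k$. Every block of length $T_n$ in $\omega_0\cdots\omega_{n-1}$ contains all three letters, and thus
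\begin{equation*}
2^{m}L_{n-m}\le(6/7)^{\lfloor m/T_n\rfloor}L_n\qquad(0\le m\le n).
\end{equation*}
Multiply by $m^5$ and sum over $m$.
\end{IEEEproof}

Let $F=\langle a\rangle*V$ be the free product. We call its elements \emph{words} and write $|f|$ for the length of the reduced form of $f$. A word can be read in any $G_k$. By \eqref{eq:rec}, each letter $z\in V$ of $f$ contributes $z$ to one first-level section and $e_k(z)$ to the other. Both sections are thus given by words of length at most $(|f|+1)/2$.

For $z\in\{b,c,d\}$, let $N_z$ be the normal closure in $F$ of $(az)^2$. It lies in the commutator subgroup $[F,F]$, and $z$ is central modulo $N_z$.

We need two known substitutions. The first carries a word to a single vertex; see \cite{Gri84,Lys85}. For each $k$, choose a letter $y_k$ that is active at level $k$, taking $y_k=\omega_{k-1}$ whenever $k\ge1$ and $\omega_{k-1}\ne\omega_k$. Define endomorphisms of $F$ by
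\begin{equation*}
\sigma_k:\ a\mapsto ay_ka,\ \ z\mapsto z,\qquad\qquad
\phi_k:\ a\mapsto y_k,\ \ z\mapsto e_k(z)\qquad(z\in V).
\end{equation*}
Checking on generators shows that, in $G_k$,
\begin{equation}\label{eq:sigma}
\sigma_k(f)=(\phi_k(f),f).
\end{equation}
Put $\sigma_k^1(f)=\sigma_k(f)$ and $\sigma_k^0(f)=a\sigma_k(f)a$. For a vertex $v=v_1\cdots v_r$, put $\sigma_k^v=\sigma_k^{v_1}\circ\cdots\circ\sigma_{k+r-1}^{v_r}$.

\begin{lemma}\label{lem:one}
Let $v$ be a vertex of length $r$, and read $\sigma_k^v(f)$ in $G_k$.
\begin{enumerate}
\item[(a)] It fixes $v$, its section at $v$ is $f$, and $|\sigma_k^v(f)|\le2^r(|f|+3)$.
\item[(b)] If $r\ge1$ and $f\in N_{\omega_{k+r-1}}$, it is supported below $v$ and lies in $[F,F]$.
\item[(c)] If $\omega_k=\dots=\omega_{k+r-1}=x$ and $f$ is conjugate to $x$ in $F$, it is supported below $v$ and is conjugate to $x$ in $F$.
\end{enumerate}
\end{lemma}
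\begin{IEEEproof}
Part (a) follows from \eqref{eq:sigma} and the bound $|\sigma_j^i(f)|\le2|f|+3$. For (c), use $\sigma_j(x)=x$ and $\phi_j(x)=1$ at each level $j$ with $\omega_j=x$.

For (b), let $f\in N_{\omega_j}$. Then $\phi_j(f)=1$, so $\sigma_j^i(f)$ is supported below $i$. The word $\sigma_j((a\omega_j)^2)=(ay_ja\,\omega_j)^2$ is trivial modulo $N_{\omega_j}$, and also modulo $N_{y_j}$. Hence $\sigma_j^i(f)\in N_{\omega_j}\cap N_{y_j}$. If $j\ge1$, then $\omega_{j-1}\in\{\omega_j,y_j\}$, so the argument can be repeated at level $j-1$.
\end{IEEEproof}

By (a) and induction, $G_k$ is transitive on every level. Any vertex of length $s$ can therefore be sent to any other by a word of length less than $2^s$.

The second substitution, due to Bartholdi and Erschler \cite{BE12,BE14} and also used in \cite{EZ20}, carries a word to all the vertices of a level at once, up to conjugation by $a$. To keep track of this conjugation, let $\tau_v=a$ if $v$ has an odd number of zeros, and $\tau_v=1$ otherwise. For $g$ fixing $v$, define the \emph{twisted section}
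\begin{equation*}
\tw gv=\tau_v\,(g|_v)\,\tau_v .
\end{equation*}
It is a homomorphism on the stabilizer of $v$. Let $w$ be a nonempty string, and let $v\star w$ be $v$ followed by the image of $w$ under $\tau_v$. Then $\tau_{v\star w}=\tau_w$. Since $a$ has trivial sections at nonempty strings, it follows that
\begin{equation}\label{eq:twist}
\text{if $g$ fixes $v$ and $\tw gv$ fixes $w$, then $g$ fixes $v\star w$ and }\ \tw g{v\star w}=\tw{(\tw gv)}w .
\end{equation}
For $k\ge1$, let $F_k$ be the kernel of the homomorphism $F\to\langle a\rangle$ given by $a\mapsto a$ and $z\mapsto e_{k-1}(z)$. It has index two and contains $[F,F]$. Put $F_0=F$.

\begin{lemma}\label{lem:all}
For each $f\in F_k$ there is an element $\Delta_k(f)\in G_0$, of length at most $3L_k|f|$, that fixes every vertex of length $k$ and has twisted section $f$ at each of them.
\end{lemma}
\begin{IEEEproof}
The case $k=0$ is trivial. Let $k\ge1$, and call $[z]=az$, for $z\in V$, a \emph{syllable}. Write $f$ as a string of syllables, using $a=[1]$ and $z=[1][z]$. Since $f\in F_k$, an even number of these syllables are idle at level $k-1$. Define a substitution $\zeta_j$ on strings of syllables by
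\begin{equation*}
[1]\mapsto[1],\qquad [x]\mapsto[y][x][yx],\qquad [z]\mapsto[z][z]\ \ \text{for $z$ active at level $j$},
\end{equation*}
where $x=\omega_j$ and $y=y_j$. In $G_j$ the three images equal $a$, $(x,axa)\,a$ and $(za,az)$. Let $\theta$ be the tree automorphism $(a,1)$. In all three cases, the image of a syllable $[z]$ equals $\theta\,(az,az)\,a^{\delta}\,\theta$, where $\delta=1$ if $z$ is idle at level $j$ and $\delta=0$ otherwise. Elements of the form $(g,g)$ commute with $a$. Hence a string $g$ with an even number of syllables idle at level $j$ satisfies
\begin{equation*}
\zeta_j(g)=\theta\,(g,g)\,\theta=(aga,g).
\end{equation*}
Both twisted sections of this element are $g$. Moreover, $\zeta_j(g)$ has an even number of syllables, and the product of their labels in $V$ is $1$. So, at any level, it has an even number of active syllables and an even number of idle ones.

We may therefore iterate. By \eqref{eq:twist}, $\Delta_k(f)=\zeta_0\circ\cdots\circ\zeta_{k-1}(f)$ has the required twisted sections. By Definition~\ref{def:scales}, this composition turns $[z]$, for $z\ne1$, into $\beta_k(z)$ syllables. Each letter of $f$ thus contributes at most $2L_k+1$ to the length.
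\end{IEEEproof}

The last preliminary lemma sends any vertex into a fixed sparse set by means of a single conjugate of a given element.

\begin{lemma}\label{lem:exchange}
Suppose that $\kappa\in G_k$ fixes a vertex of length $t$ and has section $a$ there. Let $p=viw$, where $|v|=t$, $i\in\{0,1\}$ and $|w|=s$. Then there is a word $u$ with $|u|\le C2^{t+s}$ such that $\kappa^u$ maps $p$ to $v(1-i)1^s$.
\end{lemma}
\begin{IEEEproof}
Put $l=k+t$. Choose a word $h$ with $|h|\le2^s$ that maps $w$ to $1^s$ in $G_{l+1}$ and for which $|\phi_l(h)|$ is even. The parity can be arranged by appending $y_l$, which fixes $1^s$ and has $\phi_l(y_l)=a$.

The reduced form of $\phi_l(h)$ alternates between $a$ and $y_l$, and $\phi_l$ exchanges these two letters. If $f$ is its second half, then its first half is $\phi_l(f)^{-1}$. Hence $\phi_l(fh)=f$, and $\sigma_l(fh)=(f,fh)$ by \eqref{eq:sigma}. Let $g=\sigma_l(fh)$ if $i=0$, and $g=a\sigma_l(fh)a$ if $i=1$. In both cases $a^g$ maps $iw$ to $(1-i)(wh)=(1-i)1^s$, and $|g|\le C2^s$.

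Next choose $u_1$, with $|u_1|<2^t$, that maps the vertex in the hypothesis to $v$. Its section $f_1$ at that vertex has length at most one. The element $\kappa^{u_1}$ fixes $v$ and has section $a^{f_1}$ there. For $u=u_1\,\sigma_k^v(f_1^{-1}g)$, the element $\kappa^u$ fixes $v$ and has section $a^g$ there. Lemma~\ref{lem:one}(a) bounds $|u|$.
\end{IEEEproof}

\subsection{Proof of Theorem~\ref{thm:main}}
The idea of the lower bound is as follows. We try to store one bit at each of a positive proportion of the vertices of a deep level, by making the section there either trivial or equal to a given involution $\kappa$. Suppose that at level $k$ any pattern of bits can be written at cost $D$. By Lemma~\ref{lem:all}, we can also apply one common word at all these vertices, at cost about $L_k$ per letter. Alternating the two operations, we run the same program at every vertex, with different input bits. The program is designed to spread about $2^r$ bits over the descendants $r$ levels further down.

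For a general $\omega$, the ratio $L_k/2^k$ may grow arbitrarily slowly. We therefore cannot afford to lose a constant factor each time a program is run. The program must use $\kappa$ essentially once per stored bit. To achieve this, take an element $Q$ that writes a bit, and a conjugate $z$ of $\kappa$ that moves the support of $Q$ into a small discarded part of the tree. Then $z^\epsilon Qz^\epsilon$ writes the bit if $\epsilon=0$ and throws it away if $\epsilon=1$. Displacing a support by conjugation is a classical device, and on its own it uses $\kappa$ twice. But if one $z$ serves many consecutive elements $Q$, the adjacent powers of $z$ merge, and each bit costs only one use.

We now make this precise.

\begin{definition}
Let $\kappa\in G_k$ and $\kappa'\in G_{k+r}$ be elements of order two, with $r\ge1$.

We say that $\kappa$ is \emph{controlled on $U\subseteq\{0,1\}^k$ at cost $D$} if for each $\eta\in\{0,1\}^U$ there is $g\in G_0$, of length at most $D$, that fixes every $v\in U$ and has $\tw gv=\kappa^{\eta_v}$.

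A \emph{program} from $\kappa$ to $\kappa'$, with $N$ \emph{slots} and \emph{output set} $W\subseteq\{0,1\}^r$, is a list of words $f_0,\dots,f_N\in F_k$ with the following property. For each $\eta\in\{0,1\}^W$ there is $\epsilon\in\{0,1\}^N$ such that
\begin{equation*}
f_0\,\kappa^{\epsilon_1}f_1\,\kappa^{\epsilon_2}\cdots\kappa^{\epsilon_N}f_N\in G_k
\end{equation*}
fixes every $w\in W$ and has twisted section $(\kappa')^{\eta_w}$ there. The \emph{length} of the program is $\sum_i|f_i|$.

We call $\kappa$ a \emph{switch of depth $t$} if
\begin{itemize}
\item[(c1)] $\kappa$ fixes a vertex of length $t$ and has section $a$ there, and
\item[(c2)] either $k=0$, or $\kappa$ commutes in $G_k$ with a letter that is not in $F_k$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:compose}
Suppose that $\kappa\in G_k$ is controlled on $U$ at cost $D$, and that there is a program from $\kappa$ to $\kappa'$ with $N$ slots, length $S$ and output set $W$. Then $\kappa'$ is controlled on a set of size $|U||W|$ at cost $ND+3L_kS$.
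\end{lemma}
\begin{IEEEproof}
The set is $\{v\star w:v\in U,\ w\in W\}$. Given a pattern on it, choose for each $v\in U$ an input $\epsilon^{(v)}$ for which the program produces the part of the pattern below $v$. For each $i$, let $g_i$ have length at most $D$ and twisted section $\kappa^{\epsilon_i^{(v)}}$ at every $v\in U$. All factors of
\begin{equation*}
\Delta_k(f_0)\,g_1\,\Delta_k(f_1)\cdots g_N\,\Delta_k(f_N)
\end{equation*}
fix every $v\in U$. The twisted section of the product at $v$ is thus the value of the program on $\epsilon^{(v)}$. Now apply \eqref{eq:twist}, and Lemma~\ref{lem:all} for the length.
\end{IEEEproof}

The central step is the construction of the program.

\begin{lemma}\label{lem:block}
Let $\kappa\in G_k$ be a switch of depth $t$, and let $s\ge1$. There are an integer $r$ with $t+2s+1\le r\le t+3s+4$, an element $\kappa'\in G_{k+r}$ of order two, and a program from $\kappa$ to $\kappa'$ with
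\begin{equation*}
N\le2^r,\qquad S\le C4^r,\qquad|W|=(1-2^{-s})^2\,2^r .
\end{equation*}
Moreover, either $\kappa'$ is the letter $\omega_{k+r-1}$, or $\kappa'$ is a switch of depth at most $s+3$.
\end{lemma}
\begin{IEEEproof}
Once $r$ is chosen, $W$ will be the set of $w\in\{0,1\}^r$ such that neither $w_{t+2}\cdots w_{t+s+1}$ nor $w_{r-s+1}\cdots w_r$ equals $1^s$. These two windows are disjoint, so $W$ has the stated size. We first choose $r$ and $\kappa'$, and find words $Q_w\in[F,F]$, for $w\in W$, such that in $G_k$:
\begin{itemize}
\item[(i)] $Q_w$ fixes level $r$ and is supported below the prefix of $w$ of length $t+s+1$;
\item[(ii)] $\tw{Q_w}w=\kappa'$, and $Q_w$ has trivial section at every other vertex of $W$;
\item[(iii)] $|Q_w|\le C2^r$.
\end{itemize}
Among the four letters of $\omega$ with indices $k+t+2s,\dots,k+t+2s+3$, two are equal. Choose $j<j'$ in this range with $\omega_j=\omega_{j'}=x$ and with no occurrence of $x$ between them.

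\emph{Case A: $\omega_{j'}=\dots=\omega_{j'+s}=x$.} Let $k+r=j'+s+1$ and $\kappa'=x$. Write $w\in W$ as $w'w''$ with $|w''|=s$, and put
\begin{equation*}
f=\sigma_{j'+1}^{w''}(\tau_wx\tau_w)\cdot x,\qquad Q_w=\sigma_k^{w'}(f).
\end{equation*}
By Lemma~\ref{lem:one}(c), the first factor of $f$ is conjugate to $x$ in $F$, and in $G_{j'+1}$ it is supported below $w''$. The second factor is supported below $1^s$. Since $x$ is central modulo $N_x$, we have $f\in N_x$. As $\omega_{j'}=x$, Lemma~\ref{lem:one}(b) applies to $Q_w$. So $Q_w$ fixes level $r$, and its only nontrivial sections on that level are at $w$ and at $w'1^s\notin W$. Since $|w'|\ge t+s+1$, properties (i)--(iii) follow.

\emph{Case B: $x$ is active at some level in $\{j'+1,\dots,j'+s\}$.} Let $l$ be the first such level. Put $k+r=j+1$ and
\begin{equation*}
f=(ax)^{2^{j'-j}}\in N_x,\qquad Q_w=\sigma_k^w(f),
\end{equation*}
and let $\kappa'$ be $f$ read in $G_{j+1}$. We have $(ax)^2=(xa,ax)$ at a level where $x$ is active, and $(ax)^2=(x,x)$ at a level where it is idle. Hence $\kappa'$ fixes level $j'-j$, and all its sections there equal $x$. So $\kappa'$ has order two. It fixes $1^{l-j-1}0$ with section $a$, and this vertex has length $l-j\le s+3$. Also $a\kappa'a=(\kappa')^{-1}=\kappa'$. Thus $\kappa'$ is a switch of depth at most $s+3$, and twisting does not change it. Since $\omega_j=x$ and $|f|\le16$, Lemma~\ref{lem:one}(a),(b) gives (i)--(iii).

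In both cases $r$ lies in the stated range. We now assemble the program. Let $p$ be a prefix of length $t+s+1$ of a vertex of $W$. By (c1) and Lemma~\ref{lem:exchange}, there is a word $u_p$ of length at most $C2^{t+s}$ such that $z_p=\kappa^{u_p}$ maps $p$ to a vertex ending in $1^s$. That vertex has no descendant in $W$. By (c2), we may assume $u_p\in F_k$, after multiplying $u_p$ on the left by a letter that commutes with $\kappa$.

Let $w(1),\dots,w(m)$ be the descendants of $p$ in $W$. Given $\eta\in\{0,1\}^W$, put $\delta_i=1-\eta_{w(i)}$ and
\begin{equation}\label{eq:chain}
P_p=\prod_{i=1}^m z_p^{\delta_i}\,Q_{w(i)}\,z_p^{\delta_i}
=z_p^{\delta_1}\,Q_{w(1)}\,z_p^{\delta_1\oplus\delta_2}\,Q_{w(2)}\cdots z_p^{\delta_{m-1}\oplus\delta_m}\,Q_{w(m)}\,z_p^{\delta_m},
\end{equation}
where $\oplus$ is addition modulo two. The second equality holds because $z_p^2=1$.

Each factor of the first product fixes level $r$. If $\delta_i=1$, the factor is supported below the image of $p$ under $z_p$, so it has trivial sections throughout $W$. If $\delta_i=0$, the factor is $Q_{w(i)}$. By (ii), the product of all the $P_p$, in a fixed order, has twisted section $(\kappa')^{\eta_w}$ at every $w\in W$.

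Substituting $z_p^\epsilon=u_p^{-1}\kappa^\epsilon u_p$ in the right-hand side of \eqref{eq:chain} displays this product as a program. Its words lie in $F_k$ and do not depend on $\eta$. Each $p$ contributes
\begin{equation*}
m+1=(1-2^{-s})\,2^{r-|p|}+1\le2^{r-|p|}
\end{equation*}
slots, because $r-|p|\ge s$. Hence $N\le2^r$. Each word of the program has length at most $C2^r$, so $S\le C4^r$.
\end{IEEEproof}

Iterating this construction gives the first half of the theorem.

\begin{lemma}\label{lem:lower}
We have $\log\gamma_\omega(L_n)\ge2^n/(C\,T_n^6)$.
\end{lemma}
\begin{IEEEproof}
Put $s(m)=\lceil\frac54\log_2m\rceil$. Fix an absolute constant $m_0\ge2$ such that $4s(m)+9\le m/2$ for all $m\ge m_0$.

We move down the tree, keeping an element $\kappa\in G_k$ of order two that is controlled on a set $U$ at cost $D$. We maintain the following condition: either $\kappa$ is a switch of depth at most $s(n-k)+5$, or $\kappa$ is the letter $\omega_{k-1}$. We start with $k=0$ and $\kappa=a$, which is a switch of depth $0$, controlled at the root at cost $1$. As long as $m=n-k\ge m_0$, we make one of two steps.

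Suppose first that $\kappa$ is the letter $x=\omega_{k-1}$ and that $\omega_k=x$ as well. Take $y\in\{b,c,d\}\setminus\{x\}$. Then $ya$ and $ay$ lie in $F_k$, and
\begin{equation*}
x^{\eta_1}\cdot ya\cdot x^{\eta_0}\cdot ay=(ax^{\eta_0}a,\;x^{\eta_1}).
\end{equation*}
This is a program from $x\in G_k$ to $x\in G_{k+1}$ with $r=1$, $N=2$, $S=4$ and $W=\{0,1\}$. It preserves the condition.

In all other cases $\kappa$ is a switch of depth at most $s(m)+5$. Indeed, if $\kappa=\omega_{k-1}\ne\omega_k$, then $\kappa=(a,\omega_{k-1})$ and $\kappa$ commutes with the letter $\omega_k\notin F_k$, so it is a switch of depth one. Apply Lemma~\ref{lem:block} with $s=s(m)$. Then $r\le4s(m)+9\le m/2$, so $s(m)+3\le s(m-r)+5$, and the condition is preserved.

In either step we have $N\le2^r$, $S\le C4^r$, $2^r\le Cm^5$ and $|W|\ge(1-m^{-5/4})^22^r$. By Lemma~\ref{lem:compose}, the new cost $D'$ and the new set $U'$ satisfy
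\begin{equation*}
\frac{D'}{2^{k+r}}\le\frac D{2^k}+C(n-k)^5\frac{L_k}{2^k},\qquad
\frac{|U'|}{2^{k+r}}\ge\bigl(1-m^{-5/4}\bigr)^2\,\frac{|U|}{2^k}.
\end{equation*}
No value of $m$ occurs twice, and $\prod_{m\ge2}(1-m^{-5/4})^2>0$. The process stops at a level $k$ with $n-m_0<k\le n$. At that point $|U|\ge2^n/C$ and, by Lemma~\ref{lem:gain},
\begin{equation*}
D\le2^n+C\sum_{j=0}^{n-1}(n-j)^5\,2^{n-j}L_j\le C\,T_n^6L_n .
\end{equation*}
Since $\kappa\neq1$, different patterns on $U$ give different elements of $G_0$. The ball of radius $D$ therefore has at least $2^{|U|}$ elements, and \eqref{eq:submult} finishes the proof.
\end{IEEEproof}

For the other half we use the weights of \cite{Bar98,BE14}. We include the argument in order to obtain constants that are uniform in $\omega$.

\begin{lemma}\label{lem:upper}
We have $\log\gamma_\omega(3L_n)\le C\,T_n2^n$.
\end{lemma}
\begin{IEEEproof}
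For a reduced word $f$, let $B_k(f)$ be the sum of $\beta_k(z)$ over its letters $z\in\{b,c,d\}$. Put $\mu_k=2\min_zq_k(z)$. By \eqref{eq:q}, $\mu_{k+1}=2q_k(\omega_k)\le L_k$.

At level $k$, give $a$ the weight $\mu_k$, and give $z\in\{b,c,d\}$ the weight $\beta_k(z)-\mu_k$. If $\{x,y,z\}=\{b,c,d\}$, then $\beta_k(z)=q_k(x)+q_k(y)$. So the weights are nonnegative, and the weights of $x$ and $y$ together exceed that of $z$ by $2q_k(z)-\mu_k\ge0$. Hence reducing a word does not increase its weight. A reduced word alternates between $a$ and letters of $V$, so $B_k(f)$ is at most its weight plus $\mu_k$.

Let $f_0,f_1$ be the reduced words for the two sections of $f$ in $G_k$. Before reduction, an active letter $z$ of $f$ contributes $z$ and $a$ to these words, of total weight $\beta_{k+1}(z)=2\beta_k(z)$. The letter $\omega_k$ contributes only itself, of weight $L_k-2q_k(\omega_k)=2\beta_k(\omega_k)$. Therefore
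\begin{equation*}
B_{k+1}(f_0)+B_{k+1}(f_1)\le2B_k(f)+2L_k .
\end{equation*}
Let $|f|\le3L_n$, and iterate down to level $n$. Since $\sum_{k<n}L_k\le L_n$, the resulting words $f_v$ satisfy
\begin{equation}\label{eq:mass}
\sum_{v\in\{0,1\}^n}B_n(f_v)\le4\cdot2^nL_n .
\end{equation}

Let $z^*$ be a letter that minimizes $\beta_n$. All values of $\beta_n$ are below $L_n/2$, so the other two letters have $\beta_n\ge L_n/4$. We also have $\beta_n(z^*)\ge3^{-T_n}L_n$. Indeed, if $T_n\le n$, then $z^*=\omega_j$ for some $j$ with $n-T_n\le j<n$, and $\beta_n(z^*)\ge L_j$. If $T_n=n+1$, then $3^{-T_n}L_n\le1$. By \eqref{eq:mass}, the words $f_v$ together contain at most $4\cdot3^{T_n}2^n$ letters from $\{b,c,d\}$, and at most $16\cdot2^n$ of these differ from $z^*$.

List these letters word by word, with a separator after each word. Put $K=17\cdot2^n$, and pad the list with $z^*$ to length $3^{T_n}K$. At most $K$ symbols of the list differ from $z^*$, so there are at most $(3e\cdot3^{T_n})^K$ possible lists. The element of $G_0$ given by $f$ is determined by this list, by two bits per word recording an initial and a final $a$, and by its action on level $n$. There are fewer than $2^{2^n}$ such actions, and the bound follows.
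\end{IEEEproof}

Since $L_{n+1}\le3L_n$, Lemmas~\ref{lem:lower} and~\ref{lem:upper} prove Theorem~\ref{thm:main}.

\subsection{Proof of Theorem~\ref{thm:random}}
Almost surely $\omega$ is not eventually constant, so \eqref{eq:loglog} holds. Theorem~\ref{thm:matrix} in the Appendix gives, almost surely,
\begin{equation}\label{eq:mart}
\log L_n=n\lambda+\sum_{k<n}Y_k+O(1),
\end{equation}
where $(Y_k)$ is a bounded, stationary and ergodic sequence of martingale differences with variance $\varsigma^2>0$. For such a sequence, $n^{-1/2}\sum_{k<n}Y_k$ converges in distribution to a centered Gaussian variable of variance $\varsigma^2$ \cite{Bil61}. Moreover, $(2n\log\log n)^{-1/2}\sum_{k<n}Y_k$ almost surely has upper limit $\varsigma$ and lower limit $-\varsigma$ \cite{Sto70}. Put $\nu=\varsigma\lambda^{-3/2}\log2$.

Fix a real number $x$, and let $m=\lceil\lambda^{-1}\log R+x\sqrt{\log R}\,\rceil$. Then $(\log R-m\lambda)/\sqrt m\to-x\lambda^{3/2}$, and hence
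\begin{equation*}
\mathbb P\bigl(n(R)\ge m\bigr)=\mathbb P\bigl(\log L_m\le\log R\bigr)\longrightarrow\Phi\bigl(-x\lambda^{3/2}/\varsigma\bigr),
\end{equation*}
where $\Phi$ is the standard Gaussian distribution function. Together with \eqref{eq:loglog}, this proves the first part.

For the second part, note that $\log R=\log L_{n(R)}+O(1)$. By \eqref{eq:loglog} and \eqref{eq:mart}, almost surely
\begin{equation*}
X(R)=-\alpha\sum_{k<n(R)}Y_k+O(\log\log R).
\end{equation*}
The index $n(R)$ takes every nonnegative integer value, and $n(R)\sim\lambda^{-1}\log R$. The claim thus follows from the law of the iterated logarithm for $(Y_k)$.

Finally, Theorem~\ref{thm:matrix} gives $\lambda=\mathbb E\log(2+P_0(\omega_0))$, where $P_0$ is a random probability vector independent of $\omega_0$. For uniform letters, $P_0(\omega_0)$ lies in $[0,1]$ and has mean $1/3$. By concavity of the logarithm,
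\begin{equation*}
\tfrac23\log2+\tfrac13\log3\le\lambda\le\log\tfrac73 ,
\end{equation*}
which gives $0.818<\alpha<0.837$. \hfill\IEEEQED

\section{Comparison of Typical Groups}\label{sec:compare}
Grigorchuk \cite{Gri84} constructed particular sequences whose groups have incomparable growth. The estimates above show that this behavior is typical, even though the growth exponents of typical groups coincide.

\begin{corollary}
Let $\omega$ and $\omega'$ be independent sequences with the same distribution, as in Theorem~\ref{thm:random}. Almost surely, neither $\gamma_\omega\lesssim\gamma_{\omega'}$ nor $\gamma_{\omega'}\lesssim\gamma_\omega$.
\end{corollary}
\begin{IEEEproof}
Use primes for the quantities attached to $\omega'$. The variables $Y'_k-Y_k$ are bounded martingale differences of variance $2\varsigma^2$. They form a stationary ergodic sequence, being a factor of the sequence of independent pairs of letters. By \eqref{eq:mart} and the law of the iterated logarithm, almost surely $L'_n\ge e^{\sqrt n}L_n$ for infinitely many $n$.

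For such an $n$, put $R=L_n$. Consecutive scales differ by a factor of at most three, so $n'(R)\le n-\sqrt n/\log3$. By \eqref{eq:loglog}, the ratio $\log\gamma_\omega(R)/\log\gamma_{\omega'}(R)$ tends to infinity along these radii. In view of \eqref{eq:submult}, this rules out $\gamma_\omega\lesssim\gamma_{\omega'}$. The other direction is symmetric.
\end{IEEEproof}

In particular, every $\simeq$-class of growth functions has probability zero. Random Grigorchuk groups have a typical growth exponent, but no typical growth function.

\appendix
Limit theorems for products of nonnegative random matrices are classical \cite{FK60,Hen97}. We derive the form used above, including the positivity of the variance, by Gordin's method \cite{Gor69}. Extend $\omega$ to a two-sided sequence of independent and identically distributed letters, and let $\mathcal F_k$ be generated by the $\omega_j$ with $j<k$. Constants here may depend on the distribution of the letters.

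\begin{theorem}\label{thm:matrix}
Under the assumptions of Theorem~\ref{thm:random}, there are a constant $\lambda>\log 2$ and a bounded stationary sequence $(Y_k)$, which is a factor of $\omega$, with the following properties. The variable $Y_k$ is $\mathcal F_{k+1}$-measurable, $\mathbb E[Y_k\mid\mathcal F_k]=0$, $\mathbb EY_0^2>0$, and almost surely
\begin{equation*}
\sup_n\Bigl|\log L_n-n\lambda-\sum_{k=0}^{n-1}Y_k\Bigr|<\infty .
\end{equation*}
Moreover, $\lambda=\mathbb E\log(2+P_0(\omega_0))$ for an $\mathcal F_0$-measurable probability vector $P_0$.
\end{theorem}
\begin{IEEEproof}
Each $M_z$ preserves the open positive cone and does not expand Hilbert's projective metric. The matrix $M_dM_cM_b$ has positive entries. By Birkhoff's theorem \cite{Bir57}, its image has finite diameter, and it contracts the metric by a factor $\vartheta<1$. The block $bcd$ almost surely occurs infinitely often in the past. Hence, as $m\to\infty$, the normalizations of $M_{\omega_{k-1}}\cdots M_{\omega_{k-m}}\mathbf 1$ converge to a positive, $\mathcal F_k$-measurable probability vector $P_k$. The vector $P_{k+1}$ is proportional to $M_{\omega_k}P_k$. Put
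\begin{equation*}
\xi_k=\log\|M_{\omega_k}P_k\|_1=\log\bigl(2+P_k(\omega_k)\bigr),\qquad\lambda=\mathbb E\xi_0>\log2 .
\end{equation*}
With $A_n=M_{\omega_{n-1}}\cdots M_{\omega_0}$, we have $\sum_{k=0}^{n-1}\xi_k=\log\|A_nP_0\|_1$. By \eqref{eq:q}, $L_n=\|A_n\mathbf 1\|_1$. Since $P_0$ is positive, $\log L_n-\sum_{k=0}^{n-1}\xi_k$ is almost surely bounded.

Let $J_m$ be the number of $i$ with $0\le i<\lfloor m/3\rfloor$ and $\omega_{3i}\omega_{3i+1}\omega_{3i+2}=bcd$. Replacing $P_0$ by any other positive probability vector changes $\xi_m$ by $O(\vartheta^{J_m})$. The variable $J_m$ is binomial, so $\mathbb E\vartheta^{J_m}$ decays exponentially in $m$. The same is then true of $\|\mathbb E[\xi_m\mid\mathcal F_0]-\lambda\|_\infty$. Consequently
\begin{equation*}
H_k=\sum_{j\ge k}\mathbb E[\xi_j-\lambda\mid\mathcal F_k]
\end{equation*}
is bounded, and $Y_k=\xi_k-\lambda+H_{k+1}-H_k$ has all the stated properties except possibly the positivity of the variance.

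Suppose that $\mathbb EY_0^2=0$. Then, almost surely, $|\log\|A_nP_0\|_1-n\lambda|\le2\|H_0\|_\infty$ for every $n$. The event $\omega_0=\dots=\omega_{n-1}=b$ has positive probability. On it, $\|A_nP_0\|_1\le2^{n+1}$, because the column sums of $M_b^n$ are $2^{n+1}-1$, $2^n$ and $2^n$. Letting $n\to\infty$ gives $\lambda\le\log2$, a contradiction.
\end{IEEEproof}

\end{document}
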